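\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\def\R{{\bf R}}\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\A{{\bf A}}\def\F{{\bf F}}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\k{\kappa}\def\la{\lambda}\def\s{\sigma}
\def\Pic{{\rm Pic}}\def\Hom{{\rm Hom}}\def\Re{{\rm Re}}
\def\cL{{\cal L}}\def\cU{{\cal U}}\def\cZ{{\cal Z}}\def\cE{{\cal E}}\def\cY{{\cal Y}}
\def\fh{{\mathfrak h}}\def\fg{{\mathfrak g}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\newcommand{\sub}[1]{\bigskip\noindent{\bf #1}\hskip 0.5cm}
\newenvironment{st}[1]{\par\bigskip\noindent{\bf #1}\hskip 0.5cm\itshape}{\par\bigskip}
\def\pf{{\em Proof.} }\def\qed{\hfill$\Box$\par}

\title{Height zeta functions of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\sub{1.1}
Let $X$ be a smooth projective rational variety over $\Q$ and $L$ a big line bundle on $X$. A metrization $\cL$ of $L$ will be an adelic metric which is smooth at infinity and locally constant at the finite places. It defines a height $H_\cL$, and for $\cU\subset X(\Q)$ we put
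$$
N_\cU(\cL,R)=\#\{x\in\cU\mid H_\cL(x)\le R\},\qquad
Z_\cU(\cL,s)=\sum_{x\in\cU}H_\cL(x)^{-s}.
$$
Let $a(L)$ be the least $a$ for which $aL+K_X$ lies in the effective cone, and $b(L)$ the codimension of the smallest face containing $a(L)L+K_X$. The conjectures of Manin, Batyrev and Peyre \cite{FMT,BM,Pe1,Pe2} predict that $N_\cU(\cL,R)$ grows like $R^{a(L)}(\log R)^{b(L)-1}$ when $\cU$ is the complement of a suitable thin set. In their analytic form they ask for more: $Z_\cU(\cL,s)$ should continue meromorphically across the line $\Re(s)=a(L)$.

Strauch and Tschinkel \cite{ST} proved this for toric bundles over flag varieties, combining the cases of flag varieties \cite{FMT} and toric varieties \cite{BT}. They presented their theorem as a step towards spherical varieties. We prove it here for all split spherical varieties over $\Q$.

\sub{1.2}
Let $G$ be a split connected reductive group over $\Q$ with Borel subgroup $B$. A smooth projective geometrically integral $G$-variety $X$ is {\em spherical} if $B$ has an open orbit $X^o$. We call it {\em split} if the geometric components of $X-X^o$ are defined over $\Q$. Each simple root $\a$ of type $2a$, also called type $N$, determines a unit $\s_\a$ on $X^o$ which is not geometrically a square (see 2.2). Put
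$$
\cU=\{x\in X^o(\Q)\mid \s_\a(x)\notin\Q^{\times2}\ \mbox{for all $\a$ of type $2a$}\}.
$$
The complement of $\cU$ is thin, and $\cU=X^o(\Q)$ if there are no such roots.

\begin{st}{Theorem 1.2}
Let $X$ be a smooth projective split spherical variety over $\Q$, let $L$ be a big line bundle and $\cL$ any metrization. There exist $\delta,\delta'>0$ with the following properties.

a) The series $Z_\cU(\cL,s)$ converges for $\Re(s)>a(L)$ and continues meromorphically to $\Re(s)>a(L)-\delta$, with polynomial growth in vertical strips. Its only pole there is $s=a(L)$, of order exactly $b(L)$.

b) There is a polynomial $P_\cL$ of degree $b(L)-1$ such that
$$
N_\cU(\cL,R)=R^{a(L)}P_\cL(\log R)+O(R^{a(L)-\delta'}).
$$

c) For $L=-K_X$ the leading coefficient of $P_\cL$ is Peyre's constant.
\end{st}

There is no hypothesis on the generic stabilizer, which may be non-reductive and disconnected, and none on the spherical roots or the boundary. Since $L$ is only required to be big, the theorem also applies to singular split spherical varieties through an equivariant resolution. Removing a closed subset does not suffice in general: the Hilbert scheme of two points in the plane is spherical, and it needs a thin exceptional set \cite{LR}.

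Earlier results concern wonderful compactifications of adjoint groups \cite{STT,GMO}, certain homogeneous spaces with semi-simple stabilizer \cite{GO}, and some spherical varieties of semi-simple rank one \cite{BBDG}. The closest work is the recent preprint of Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT}. They obtain the leading term of the anticanonical count, without a rate, for compactifications of solvable groups and of spaces $G/H$ with $H$ connected reductive and $[H,H]$ spherical; they also treat semi-simple groups. Most of these papers allow any number field, and several allow non-split forms. We do neither, and we do not make $\delta$ explicit.

\sub{1.3}
The logarithmic heights of a point with respect to all line bundles form a vector near the dual $E^+$ of the effective cone. Let $n(h)$ be a smoothed and normalized count of the points whose height vector is close to $h$. We prove that for every large $h$ there is {\em some} edge $\xi$ of $E^+$ for which $\partial_\xi n(h)$ is exponentially small. This gives the continuation, and takes the place of the iterated residues in \cite{ST}.

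Given $h$, we delete the $B$-stable divisors whose height is small compared with $|h|$. The local structure theorem then replaces $X$ by a spherical variety for a Levi subgroup, all of whose colors have large height. On this variety we replace sums over unipotent orbits by adelic integrals. What remains is a sum over a torus, twisted by Jacobi symbols.

The main step is this replacement. It rests on an equidistribution theorem, with a polynomial rate, for the periods of an arbitrary group generated by unipotent elements (Theorem 8.1). Such a group may be unipotent, and then it has no spectral gap at any one place. However, an integer has few prime factors, and this gives a substitute for the gap on average over primes $\ell$. Two generic points which are close at $\ell$ make the period almost invariant under their displacement at a second prime $p$. By Nori's theorem these displacements generate the whole group modulo $p$, and a Hecke operator at $p$ completes the argument.

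Counting near a given height vector is Peyre's idea \cite{Pe2}. It is also used in \cite{TTT}, as are integration over unipotent orbits, periods over the norm-one points of the stabilizers, and the control of invariant vectors by sphericity. The scheme of generic points and almost invariance comes from Einsiedler, Margulis and Venkatesh \cite{EMV}. Effective theorems for semi-simple adelic periods are in \cite{EMMV,ELMW}.

\sub{1.4}
Section 2 collects the geometry, and section 3 the local integrals and an upper bound. Section 4 states the estimate for $n(h)$ and reduces it to a slice. Theorem 1.2 is deduced in section 5. The sum over the torus is evaluated in section 6. The passage from sums to integrals is justified in section 7, using the theorem on periods proved in section 8.

\bigskip\noindent
{\bf Some notations.}\hskip 0.5cm
Groups act on the left, and $\A$ is the ring of adeles of $\Q$. The letters $c,C$ denote positive constants which may change from line to line. For a rational vector $v$ in a representation and an adelic group element $g$, the {\em height} of $gv$ is the product $\|gv\|$ of its local norms. The height of a subspace is that of its Pl\"ucker vector. We write $e(x)=e^{2\pi ix}$, and $e_q(x)=e(x'/q)$ if $x\in\Q$ is congruent to $x'\in\Z$ modulo $q$.

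\section{Spherical varieties}

\sub{2.1}
We refer to \cite{Ti}, \S\S\,4, 17, 29, 30, for the facts recalled here. After a central isogeny, the derived group of $G$ is simply connected. Write $B=TU$. There is an isomorphism $X^o\simeq U_X\times A$, where $U_X$ is the unipotent radical of the stabilizer of $X^o$ and $A$ is a split torus on which $T$ acts transitively. The projection $t:X^o\to A$ is the quotient by $U$; its fibers are denoted by $X_t$. Let $M$ be the character group of $A$.

Let $D_i$, $i\in I$, be the components of $X-X^o$, and let $\rho_i\in\Hom(M,\Z)$ be the order of vanishing along $D_i$. The sequence
$$
0\to M\to\Z^I\to\Pic(X)\to0
$$
is exact, and the $D_i$ generate the effective cone. Since $\Pic(X)$ is torsion free, the map $\rho:\Z^I\to\Hom(M,\Z)$, $e_i\mapsto\rho_i$, is surjective. Put
$$
E=\{h\in\R^I\mid\rho(h)=0\},\qquad E^+=E\cap\R^I_{\ge0}.
$$
These are dual to $\Pic(X)_\R$ and to the effective cone. The measure on $E$ is normalized by $E\cap\Z^I$. The form $\omega=du\wedge dt/t$ on $X^o$ has divisor $-\sum\k_iD_i$, with all $\k_i\ge1$ \cite{Br}. We linearize each ${\cal O}(D_i)$. Its canonical section $s_i$ is a $B$-eigenvector, of weight $\varpi_i$.

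\sub{2.2}
Let $\a$ be a simple root, $P_\a$ its minimal parabolic subgroup, and $I_\a$ the set of $i$ for which $D_i$ is not $P_\a$-stable. By Luna \cite{Lu}, either $I_\a$ is empty or $\a$ has one of the following types:

\smallskip
$(b)$ \ $I_\a$ has one element $i$, and $\pa{\varpi_i}{\check\a}=1$;

$(a)$ \ $I_\a$ has two elements, and $\pa{\varpi_i}{\check\a}=1$ for both;

$(2a)$ $I_\a$ has one element $i$, and $\pa{\varpi_i}{\check\a}=2$.

\smallskip\noindent
For $x\in P_\a X^o$ consider the function $g\mapsto\prod_{i\in I_\a}s_i(gx)$ on the subgroup $SL_2$ belonging to $\a$. It is a binary form of degree 1 or 2 in the second row of $g$. Its roots are simple, because orbit maps are smooth. They define a $P_\a$-equivariant map from $P_\a X^o$ onto
$$
O_\a={\bf P}^1,\qquad{\bf P}^1\times{\bf P}^1-{\rm diagonal},\qquad{\rm Sym}^2\,{\bf P}^1-{\rm diagonal},
$$
respectively. We choose the coordinate so that $U_\a$ acts by translations. The $D_i$, $i\in I_\a$, are the loci where a root is infinite. In the last two cases call the roots $\theta_\pm$, and put
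$$
\begin{array}{lll}
\s_\a=\theta_+-\theta_-,&\theta_\a=\theta_+&\mbox{in type }a,\\
\s_\a=(\theta_+-\theta_-)^2,\quad&\theta_\a=(\theta_++\theta_-)/2\quad&\mbox{in type }2a.
\end{array}
$$
These functions are defined over $\Q$ and have no poles outside the $D_i$, $i\in I_\a$. The function $\s_\a$ is a constant multiple of an element of $M$. In type $2a$ it has a double pole along $D_i$, and $T$ acts on it by the square of a character. It is not a square over $\overline\Q$, since otherwise $D_i$ would have the two components $\theta_+=\infty$ and $\theta_-=\infty$.

\sub{2.3}
Let $D_i^o$ be the open $B$-orbit in $D_i$, and $N_i$ its normal bundle with the zero section removed. The leading coefficients of the functions in $M$ define a $B$-equivariant morphism $t_i:N_i\to A$.

\begin{st}{Lemma 2.3}
The fibers of $t_i$ are geometrically irreducible, unless $i\in I_\a$ with $\a$ of type $2a$. In that case the fiber over $t$ has two components. They are distinguished by the leading coefficient of $2\theta_\a$, which is a square root of $\s_\a(t)$.
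\end{st}

\pf If $D_i$ is $G$-stable, the local structure theorem identifies $X^o\cup D_i^o$ with the product of $U_X$ and a toric variety for $A$. The fibers are then isomorphic to $U_X$.

Let $i\in I_\a$. The map $P_\a X^o\to O_\a$ is the quotient by the unipotent radical of $P_\a$, whose fibers are affine spaces, followed by a torsor under a split torus. The group $M$ maps onto the characters of this torus. The kernel is zero in type $b$ and is generated by $\s_\a$ otherwise. Lift a basis of these characters to $M$. Near $D_i$ the lifts are coordinates on the torus, multiplied by powers of a local equation of $D_i$. This reduces us to $O_\a$. There $N_i$ has the coordinate $\nu$, the leading coefficient of the infinite root, and in types $a$ and $2a$ also the finite root. The map $t_i$ is constant, $\pm\nu$ or $\nu^2$, respectively. \qed

\section{Heights and local integrals}

\sub{3.1}
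Metrize a basis of $\Pic(X)$, and give the ${\cal O}(D_i)$ the tensor product metrics. Put $\la_{i,v}(x)=-\log\|s_i(x)\|_v$ and $\la_v=(\la_{i,v})_{i\in I}$. For a suitable origin of $A$,
$$
\pa{\chi}{\rho(\la_v(x))}=-\log|\chi(t(x))|_v\qquad(\chi\in M).
$$
Thus $h(x)=\sum_v\la_v(x)$ lies in $E$ for $x\in X^o(\Q)$, at bounded distance from $E^+$. We represent $L$ by an element of $\Z^I$ and adjust the metrics so that $H_\cL(x)=e^{\pa{L}{h(x)}}$.

For $x\in X(\Q)$ and $g\in G(\A)$ put $h_i(g,x)=\log\|g\hat x_i\|$, where $\hat x_i$ is a non-zero rational vector in the fiber of ${\cal O}(-D_i)$ at $x$. Then $h(g\g^{-1},\g x)=h(g,x)$ for $\g\in G(\Q)$. If $g\in U(\A)$ and $x\in X^o(\Q)$, then $h(g,x)=\sum_v\la_v(g_vx)$.

Fix a finite set of places $S\supset\{2,\infty\}$ outside which the metrics come from a smooth model. We take $S$ so large that the finitely many geometric constructions of this paper extend over the $S$-integers. The Tamagawa measures and the Tamagawa number are
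$$
\tau_v=e^{-\pa{\k}{\la_v}}|\omega|_v,\qquad
\tau=\tau_\infty(X(\R))\prod_p(1-p^{-1})^{\dim E}\,\tau_p(X(\Q_p))>0 .
$$
Let $\tau_{v,t}$ be the measure $e^{-\pa{\k}{\la_v}}du$ on $X_t(\Q_v)$.

\sub{3.2}
For $p\notin S$ write $\la_p(x)=m_p(x)\log p$ with $m_p(x)\in\Z^I_{\ge0}$. We call $p$ {\em ordinary} for $x$ if $m_p(x)=0$, or if $m_p(x)=e_i$ and $x$ reduces to a point of $D_i^o$. For $t\in\rho_i(p)A(\Z_p)$ put
$$
\nu_i(t)=1+\Big(\frac{p^2\s_\a(t)}{p}\Big)
$$
if $i\in I_\a$ with $\a$ of type $2a$, and $\nu_i(t)=1$ otherwise.

\begin{st}{Lemma 3.2}
There is $c>0$ such that, uniformly in $p\notin S$:

a) $\tau_{p,t}(m_p=0)=1$ for $t\in A(\Z_p)$, and $\tau_{p,t}(m_p=e_i)=\nu_i(t)/p+O(p^{-3/2})$ for $t\in\rho_i(p)A(\Z_p)$;

b) $\sum_mp^{c|m|}\sup_t\tau_{p,t}(m_p=m,\ p\mbox{ not ordinary})\ll p^{-3/2}$.

\noindent Moreover, $\sup_t\tau_{v,t}(|\la_v|\ge r)\ll e^{-2cr}$ for $v\in S$.
\end{st}

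\pf The image of $T(\Z_p)$ in $A(\Z_p)$ has bounded index and contains the kernel of reduction. Hence $\tau_{p,t}({\cal B})\ll\tau_p({\cal B})$ for every $B(\Z_p)$-invariant set ${\cal B}$. The points for which $p$ is not ordinary have $\tau_p$-measure $O(p^{-2})$. The points with $|m_p|\ge j$ have measure $O(p^{-c'j})$, by the usual bound for the set where a polynomial is small. This gives b). The last assertion follows in the same way, using a compact neighborhood of 1 in $T(\Q_v)$.

The ordinary points with $m_p=e_i$ form a union of sets of measure $p^{-\dim X-1}$ indexed by $N_i(\F_p)$. So a) follows from Lemma 2.3 and the Lang--Weil estimate. \qed

\sub{3.3}
We use the $\ell^1$-norm on $\R^I$. For $x\in X^o(\Q)$ put $\Delta(x)=\exp\sum_v|\la_v(x)|$, where $v$ runs over $S$ and the primes which are not ordinary for $x$.

\begin{st}{Proposition 3.3}
Let $Q\ge2$, and let $d$ be squarefree and prime to $S$. Then
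$$
\sum\Delta(x)^c\,e^{-\pa{\k}{h(x)}}\ll_\epsilon(Qd)^\epsilon/d,
$$
where the sum is over all $x\in X^o(\Q)$ with $|h(x)|\le\log Q$ and $m_p(x)\ne0$ for $p\mid d$.
\end{st}

\pf The quotient $U_X(\A)/U_X(\Q)$ has a fundamental domain which is the product of $U_X(\hat\Z)$ and a bounded real set. Its elements change $\la_v$ by $O(1)$ for $v\in S$, and preserve all the data at $p\notin S$. We average over this domain and unfold. The sum is then bounded by a constant times the corresponding sum over $t\in A(\Q)$ of integrals over $X_t(\A)$. Prescribe all $m_p$, and prescribe $\la_v$ up to $O(1)$ for $v\in S$. This leaves $O(1)$ values of $t$. By Lemma 3.2 the total is
$$
\ll\prod_{p\le Q^{C}}(1+C/p)\,\prod_{p\mid d}C/p .
$$
\qed

\section{Height boxes and slices}

\sub{4.1}
For a smooth function $w$ on $\R^I$, supported in the unit ball, and for $h\in E$, put
$$
n_w(h)=\sum_{x\in\cU}e^{-\pa{\k}{h(x)}}\,w(h(x)-h).
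$$
This vanishes unless $h$ is at bounded distance from $E^+$.

We shall need only the existence of power savings, and the following language spares us a hierarchy of small exponents. Take a sequence of points $h\in E$, at bounded distance from $E^+$, with $|h|\to\infty$, and put $Q=e^{|h|}$. Fix a non-principal ultrafilter on the index set. All objects may vary along the sequence unless they are called fixed, and assertions are meant to hold on a set belonging to the ultrafilter.

A number is {\em tame} if its absolute value is at most $Q^\epsilon$ for every fixed $\epsilon>0$. It is {\em negligible} if its absolute value is at most $Q^{-\delta}$ for some fixed $\delta>0$. A smooth function is tame if each of its derivatives, including that of order zero, has tame supremum. An adelic function must in addition have tame level. We use two principles.

\smallskip
(i) A positive number is either negligible or the inverse of a tame number. So a quantity is negligible if there is a tame $Y_0$ such that it is at most $Y_0Y^{-c}$ for every tame $Y\ge1$.

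(ii) If every choice of a member of a family is negligible, so is the supremum of the family. In particular, a sum of a tame number of such terms is negligible.

\smallskip\noindent
Let $J$ be the set of $i\in I$ for which $h_i/|h|$ has a positive limit.

\begin{st}{Theorem 4.1}
Let $w$ be tame.

a) If $\xi\in E$ is fixed and supported on $J$, then $n_{\partial_\xi w}(h)$ is negligible.

b) If $J=I$, then $n_w(h)-\tau\int_Ew$ is negligible.
\end{st}

The proof occupies the rest of this section and sections 6--8.

\sub{4.2}
The stabilizer of $\sum_{i\notin J}D_i$ is a parabolic subgroup $U_JG_J$, with unipotent radical $U_J$ and Levi subgroup $G_J\supset T$. By the local structure theorem (\cite{BLV}; \cite{Kn}, Theorem 2.3),
$$
X-\bigcup_{i\notin J}D_i\simeq U_J\times Z
$$
for a smooth spherical $G_J$-variety $Z$. Put $Z^o=Z\cap X^o$, and let $Z'$ be the open $G_J$-orbit in $Z$. The {\em colors} of $Z$ are the divisors $D_j\cap Z$ which meet $Z'$. All of them have $j\in J$.

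For $z\in Z'$ let $H_z\subset G_J$ be the stabilizer and $H_z^0$ its identity component. Let $H_z^+$ be the subgroup generated geometrically by the unipotent elements, and $T_z$ the torus $H_z^0/H_z^+$. The derived group $G_J'$ is a direct product of simple groups. Let $G_1$ be the product of those to which $H_z^+$ projects non-trivially.

In the adjoint group of any other factor, the image of $H_z^0$ is a spherical torus. Such a factor is therefore $SL_2$, and its root $\a$ has type $a$ or $2a$. We call these roots {\em toral}, and denote their number by $k$. For toral $\a$ the divisors $D_i$, $i\in I_\a$, are pulled back from a homogeneous space of that factor, so the other factors preserve them. It follows that $\s_\b$ is invariant under that factor for every other root $\b$ of $G_J$ of type $a$ or $2a$. Thus
\begin{equation}\label{indep}
{\rm ord}_{D_i}\,\s_\b=0\qquad(i\in I_\a,\ \a\mbox{ toral},\ \b\ne\a\mbox{ in }G_J).
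\end{equation}
Put $U_1=U_X\cap G_1$. The functions $\theta=(\theta_\a)_{\a\ \rm toral}$ and $t$ identify $U_1\backslash Z^o$ with ${\bf G}_a^k\times A$. We choose a section $z(\theta,t)$.

\sub{4.3}
Call a root $\a$ of type $2a$ {\em even} if $\s_\a$ has even order along all $D_j$, $j\in J$, and {\em odd} otherwise.

Suppose that the order along $D_j$ is odd and that $\s_\a(x)$ is a square. Then no ordinary prime has $m_p(x)=e_j$, so $\Delta(x)\ge e^{h_j(x)}$. By Proposition 3.3, omitting the odd roots from the definition of $\cU$ changes $n_w(h)$ by a negligible amount.

If $\a$ is even, the function $g\mapsto\s_\a(gz)/\s_\a(z)$ on $G_J'$ has even divisor and value 1 at the identity. Since $G_J'$ is simply connected, this function is a square. Hence the square class of $\s_\a$ is constant on $G_J(\Q)z\cap Z^o$. The conditions at the even roots therefore define a $G_J(\Q)$-invariant set $\cZ\subset Z'(\Q)$.

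Let $Y$ be tame. Choose a tame function $\psi:X(\R)\to[0,1]$ which is 1 where all $\|s_i\|_\infty\ge2/Y$ and 0 where some $\|s_i\|_\infty\le1/Y$. For $x\in X^o(\A)$ put $\la(x)=\sum_v\la_v(x_v)$ and
$$
\varphi(x)=e^{-\pa{\k}{\la(x)}}\,w(\la(x)-h)\,\psi(x_\infty).
$$
By Proposition 3.3, inserting $\psi$ changes $n_w(h)$ by at most $Y_0Y^{-c}$, with $Y_0$ tame and independent of $Y$. If $x=uz$ is counted, with $u\in U_J(\Q)$, then $u$ has tame height, because its coordinates have poles only along the $D_i$ with $i\notin J$. There is only a tame number of such $u$. By (i) and (ii) we may treat one $Y$ and one $u$ at a time. If $J=I$, then $u=1$.

\begin{st}{Proposition 4.3}
Up to a negligible error,
\begin{equation}\label{avg}
\sum_{z\in\cZ\cap Z^o}\varphi(uz)=
{\sum_{t\in A(\Q)}}'\ \sum_{\theta\in\Q^k}\int_{U_1(\A)}\varphi(uu_1z(\theta,t))\,du_1 .
\end{equation}
The prime means that $\s_\a(t)$ is not a square for any even $\a$.
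\end{st}

This will be proved in section 7.

\section{Meromorphic continuation}

\sub{5.1}
We deduce Theorem 1.2 from Theorem 4.1. Let $\Xi$ be a set of generators of the edges of $E^+$, and put $\partial=\prod_{\xi\in\Xi}\partial_\xi$. Fix $w\ge0$ with $\int_Ew=1$, and put $w_s(y)=w(y)e^{-\pa{sL-\k}{y}}$. Then
\begin{equation}\label{laplace}
Z_\cU(\cL,s)=\int_En_{w_s}(h)\,e^{-\pa{sL-\k}{h}}\,dh .
\end{equation}
By Proposition 3.3 both sides converge absolutely for $\Re(s)>a(L)$.

\begin{st}{Lemma 5.1}
For $\Re(s)$ in a bounded interval, $\partial n_{w_s}(h)\ll(1+|s|)^Ce^{-c|h|}$.
\end{st}

\pf We claim that there is $\epsilon>0$ with $|\partial n_{w_s}(h)|\le e^{-\epsilon|h|}$ whenever $|h|\ge1/\epsilon$ and $|s|\le e^{\epsilon|h|}$. Otherwise, take a sequence of counterexamples with $\epsilon\to0$. Along it $w_s$ is tame. The limit of $h/|h|$ is a non-zero point of $E^+$ with support $J$, so some $\xi\in\Xi$ is supported on $J$. Since $\partial_\xi n_w=-n_{\partial_\xi w}$, Theorem 4.1 a) gives a contradiction. For $|s|>e^{\epsilon|h|}$ use the bound $|s|^{\#\Xi}e^{o(|h|)}$, which follows from Proposition 3.3. \qed

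\medskip
Integrating by parts in (\ref{laplace}) gives
$$
Z_\cU(\cL,s)\prod_{\xi\in\Xi}\pa{sL-\k}{\xi}=\int_E\partial n_{w_s}(h)\,e^{-\pa{sL-\k}{h}}\,dh .
$$
The right side is holomorphic, with polynomial growth, for $\Re(s)>a(L)-\delta$. The zeros of the product are real and at most $a(L)$. For small $\delta$ the only possible pole is therefore $s=a(L)$.

\sub{5.2}
It remains to determine the pole.

\begin{st}{Lemma 5.2}
The function $n_w$ is bounded. It tends to $\tau$ when $h\in E^+$ and the distance from $h$ to the boundary of $E^+$ tends to infinity.
\end{st}

\pf Write $h=h_0+\sum a_\xi\xi$ with $h_0$ bounded and $a_\xi\ge0$. For $0\le r\le\max a_\xi$ put $h^{(r)}=h_0+\sum\min(a_\xi,r)\xi$. Then $|h^{(r)}|\asymp r$ for large $r$. The velocity of this path is the sum of the $\xi$ with $a_\xi>r$, and on their supports the coordinates of $h^{(r)}$ are $\gg r$. Arguing by contradiction as above, we obtain from Theorem 4.1 a)
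$$
\frac{d}{dr}\,n_w(h^{(r)})\ll e^{-cr}.
$$
So $n_w$ is bounded. If $h$ is far from the boundary, we can take $h_0=0$ and all $a_\xi\ge r$, with $r$ large. Then $n_w(h)=n_w(r\sum\xi)+O(e^{-cr})$, and Theorem 4.1 b) applies. \qed

\medskip
{\em Proof of Theorem 1.2.} Let $s$ decrease to $a(L)$ through real values. By (\ref{laplace}) and Lemma 5.2,
$$
Z_\cU(\cL,s)\asymp\int_{E^+}e^{-\pa{sL-\k}{h}}dh\asymp(s-a(L))^{-b(L)},
$$
because $a(L)L-\k$ vanishes on a face of $E^+$ of dimension $b(L)$. This proves a). Part b) follows from the Tauberian theorem in \cite{CLT}, Appendix A. For $L=\k$ and $b=\dim E$ the same argument gives
$$
\lim_{s\to1}(s-1)^bZ_\cU(\cL,s)=\tau\int_{E^+}e^{-\pa{\k}{h}}dh .
$$
Divided by $(b-1)!$, this is Peyre's constant \cite{Pe1}, since $X$ is rational and split. \qed

\section{Sums over the torus}

\sub{6.1}
We prove Theorem 4.1 by evaluating the right side of (\ref{avg}). Let $S_u$ consist of $S$ and the primes at which $u$ is not integral. For $p\notin S_u$ put
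$$
c_p(m;\theta,t)=p^{-\pa{\k}{m}}\,{\rm vol}\{u_1\in U_1(\Q_p)\mid m_p(uu_1z(\theta,t))=m\}.
$$
This function is $\Z_p^k$-periodic in $\theta$. Its integral over $\theta$ is at most $\tau_{p,t}(m_p=m)$, with equality if $m$ is supported on $J$.

Let $m=e_j$ with $j\in J$. By 2.2, the function vanishes unless $\theta$ is {\em admissible} in the following sense. If $\theta_\a$ has no pole along $D_j$, then $\theta_\a\in\Z_p$. If it has a pole, then
$$
\theta_\a\in\s_\a(t)+\Z_p\quad(\mbox{type }a),\qquad
\theta_\a\in\pm\tfrac12\sqrt{\s_\a(t)}+\Z_p\quad(\mbox{type }2a).
$$
For admissible $\theta$ and $t\in\rho_j(p)A(\Z_p)$ put $c_p^0(e_j;\theta,t)=1/p$ if $j\in I_\a$ with $\a$ toral, and $c_p^0(e_j;\theta,t)=\nu_j(t)/p$ otherwise. Put $c_p^0(0;\cdot)=c_p(0;\cdot)$, and let $c_p^0$ vanish in all remaining cases. By Lemmas 2.3 and 3.2, the difference $c_p^1=c_p-c_p^0$ is $O(p^{-3/2})$ for $m=e_j$, $j\in J$.

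Decompose (\ref{avg}) according to the values of $\la_p$ at all primes, and expand the product of the $c_p^0+c_p^1$. A term is specified by the following data:

\smallskip
-- a finite set $S'\supset S_u$, such that $c_p^1$ is used exactly at the primes of $S'-S_u$;

-- the values $\la_p$ at the primes of $S'$;

-- squarefree, pairwise coprime integers $q_j\ge1$, $j\in J$, prime to $S'$.

\smallskip\noindent
Then $t=t_0\prod_j\rho_j(q_j)$, where $t_0$ is determined up to signs by the first two data. The terms with $\prod_{p\in S'}pe^{|\la_p|}>Y'$ contribute at most $Y_0Y'^{-c}$ for some tame $Y_0$. To see this, bound the sum over $\theta$ by a tame multiple of the adelic integral and argue as in Proposition 3.3. The factors $c^1_p$ which are not covered by the bound $O(p^{-3/2})$ have $m=e_i$ with $i\notin J$. The product of such primes is tame, as is that of the primes in $S_u$.

We may therefore fix $S'$, the $\la_p$ and $t_0$, all of tame size. If $\a$ is a root of $G_J$ of type $2a$, write $q_\a$ for the variable indexed by $I_\a$. If $\a$ is toral of type $a$, write $q_\pm$ for its two variables. Put $r_\a=q_\a^2\s_\a(t)$ or $r_\a=q_+q_-\s_\a(t)$, respectively. Thus
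$$
r_\a=\s_\a(t_0)\prod_{j\in J-I_\a}q_j^{n_{\a j}},\qquad n_{\a j}={\rm ord}_{D_j}\s_\a .
$$
We have to study
\begin{equation}\label{S1}
\sum_q\frac1{\prod q_j}\prod_\a\prod_{p\mid q_\a}\Big(1+\Big(\frac{r_\a}p\Big)\Big)
\sum_\theta F(q,\theta)\,\Psi(\log q,\theta).
\end{equation}
Here $\a$ runs over the non-toral roots of $G_J$ of type $2a$. The vector $\theta$ is admissible at the primes dividing $\prod q_j$ and integral at all other primes outside $S'$.

The function $F$ is the product of the factors at the primes of $S'$. Its size is tame. For a tame integer $N$ composed of these primes, it is supported where $N\theta$ is integral at $S'$, and it depends only on $q$ and $\theta$ modulo $N$. This follows from the invariance of the metrics under congruence subgroups of $B$. The function $\Psi(y,\theta)$, $y\in\R^J$, is the integral over $U_1(\R)$. It is tame, and on its support $e^{|y-h|}$, $|\theta|$ and $|\s_\a(t)|^{\pm1}$ are tame. Finally, $\Psi$ depends on $y$ only through $\rho(y)$ and through the argument of $w$. Hence, for $\xi\in E$ supported on $J$,
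\begin{equation}\label{der}
\mbox{replacing $w$ by $\partial_\xi w$ replaces $\Psi$ by $\partial_\xi\Psi$.}
\end{equation}

\sub{6.2}
Apply Poisson's formula to each $\theta_\a$, in classes modulo $N$. By (i) only frequencies of tame height need be kept. A frequency $a\ne0$ at $\a$ produces the factor $e_{q_+}(ar_\a/q_-)$ in type $a$. In type $2a$ it produces the sum of $e_{q_\a}(ay)$ over the solutions of $y^2\equiv r_\a/4$ modulo $q_\a$. In the latter case $r_\a$ is not a square, whether $\a$ is even or odd. By (\ref{indep}), the variables belonging to $\a$ occur in no other $r_\b$. The next lemma therefore shows that all non-zero frequencies are negligible.

\begin{st}{Lemma 6.2}
Let $a\in\Q^\times$ have tame height, and let $r\in\Q^\times$ have tame denominator. Consider averages, with tame smooth weights, over dyadic ranges $q\asymp V$ or $q_\pm\asymp V_\pm$ between fixed positive powers of $Q$. The variables are squarefree, lie in given classes to a tame modulus, and are prime to $2r$, to the denominator of $a$, and to a given integer $R_0\le Q^C$.

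a) If $r/(V_+V_-)$ is tame, the average of $e_{q_+}(ar/q_-)$ over coprime pairs is negligible.

b) If $r$ is not a square and $(r/V^2)^{\pm1}$ are tame, the average of $\sum_{y^2\equiv r\,(q)}e_q(ay)$ is negligible.
\end{st}

For b) we quote Duke's theorem in its quantitative adelic form. {\em Let $\mu_D$ be the probability measure on the adelic torus orbit in $PGL_2(\A)/PGL_2(\Q)$ attached to the primitive binary forms of non-square discriminant $D$. If $f$ is smooth, compactly supported and orthogonal to the one-dimensional automorphic representations, then $\mu_D(f)\ll|D|^{-c}{\cal S}(f)$.} Here ${\cal S}$ is a fixed adelic Sobolev norm, polynomial in the level of $f$, in its derivatives and in the height of its support. See \cite{Du} and \cite{ELMV}, \S4. The rate results from the period formulas of Hecke and Waldspurger, the local estimates of \cite{CU} and the subconvexity bound of \cite{MV}. This input is needed only if $X$ has a root of type $2a$.

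\medskip
\pf a) By the reciprocity law $\bar m/n+\bar n/m\equiv1/mn\pmod1$ we may assume $V_-\ge V_+$; the correction is absorbed into the weight and the congruence conditions. Use M\"obius inversion to remove the conditions that $q_-$ be squarefree and prime to $rR_0$. The divisors larger than a tame $Y'$ contribute at most $Y_0/Y'$. What remains is an incomplete Kloosterman sum in $q_-$. By Weil's bound it is at most a tame multiple of $V_+^{1/2}+V_-/V_+$.

b) Rescaling $y$, we may assume $r\in\Z$. Write $a=a_1/a_2$ in lowest terms, and choose $\beta\in C_c^\infty(\R)$ with $\sum_{n\in\Z}\beta(x+n)=1$. The inner sum equals
$$
\sum_{y\in a_2\Z,\ y^2\equiv r\,(q)}e(ay/q)\,\beta(y/a_2q).
$$
So we are summing over primitive forms $(q,2y,(y^2-r)/q)$ of discriminant $4r$. Keep the primitivity, and remove the conditions on $q$ as in a). The large divisors are harmless, since the congruence has $O(q^\epsilon(q,r)^{1/2})$ solutions.

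The forms are now weighted by a congruence condition of tame modulus and a tame function on the real quadric. Unfolding writes the sum as $\mu_{4r}(f)$ times the volume of the torus orbit, which is $O(|r|^{1/2+\epsilon})$. Here $f$ is a Poincar\'e series with ${\cal S}(f)$ tame. It can be taken orthogonal to the characters, because $\int e(ax)\beta(x/a_2)dx=0$. Duke's theorem gives the claim. \qed

\sub{6.3}
The zero frequency in (\ref{S1}) is
\begin{equation}\label{S2}
\sum_q\frac{F_0(q)\Psi_0(\log q)}{\prod q_j}\ \prod_\a\sum_{d_\a d_\a'=q_\a}\Big(\frac{r_\a}{d_\a}\Big).
\end{equation}
Here $F_0$ and $\Psi_0$ are the integrals of $F$ and $\Psi$ over $\theta$, and $\a$ now runs over all roots of $G_J$ of type $2a$. Take the $d_\a$, the $d'_\a$ and the remaining $q_j$ as variables, and restrict them to dyadic ranges. Call a variable {\em large} if it is not tame. Call two variables {\em linked} if their Jacobi symbol occurs to an odd power after quadratic reciprocity has been applied.

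If two large variables are linked, the range contributes a negligible amount. This follows by separating the variables in $\Psi_0$ and using the bound
$$
\sum_{m\le V_1}\sum_{n\le V_2}a_mb_n\Big(\frac mn\Big)\ll(V_1V_2)^{1+\epsilon}\min(V_1,V_2)^{-1/2}
$$
for bounded coefficients supported on odd integers (\cite{HB}, Corollary 4).

If no two large variables are linked, fix the tame variables. The product of the symbols is then periodic in the large variables, with tame modulus. Squarefree pairwise coprime tuples are equidistributed among the reduced classes, with a power saving. So the sum is, up to a negligible error, a mean value over the classes times a density times an integral.

\begin{st}{Lemma 6.3}
A range in which both $d_\a$ and $d_\a'$ are large, for some $\a$, contributes a negligible amount.
\end{st}

\pf Suppose that some $n_{\a j}$ is odd. If $q_j$ has not been factored, it is linked to $d_\a$. If $q_j=d_\b d'_\b$, then $d'_\b$ is linked to $d_\a$, and $d_\b$ is linked to one of $d_\a,d'_\a$. One of $d_\b,d'_\b$ is large, so we are done.

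If all $n_{\a j}$ are even, then $\s_\a(t_0)$ is not a square. In the absence of links between large variables, the periodic factor is $(\s_\a(t_0)/d_\a)$ times a function of the product $d_\a d'_\a$. Its mean is zero. \qed

\medskip
Let $Y'$ be tame. By the lemma, the largest value of $\min(d_\a,d'_\a)$ in a range contributing more than $1/Y'$ is tame. So we may fix, for each $\a$, a tame value of the smaller factor. There remains one large variable for each $j\in J$. Up to a negligible error, the sum over these variables is a tame multiple of $\int_{\R^J}\Psi_0(y)dy$. By (\ref{der}) this integral vanishes when $w$ is replaced by $\partial_\xi w$. This proves Theorem 4.1 a).

\sub{6.4}
Now let $J=I$. The lattice $M$ is saturated in $\Z^I$, so every root of type $2a$ is odd. Let $\Sigma$ be the set of $\a$ for which $d_\a$ is the large factor.

\begin{st}{Lemma 6.4}
If $\Sigma$ is not empty, two large variables are linked.
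\end{st}

\pf Define a bilinear form on $\F_2^I$ by $b(e_i,e_j)=n_{\a j}$ if $i\in I_\a$ with $\a\in\Sigma$, and $b(e_i,e_j)=0$ otherwise. It is non-zero, and it factors through $\rho$ in the second argument. If there is no link, $b$ is alternating. It then comes from a non-zero element of $\Lambda^2(M/2M)$. The corresponding sum of quaternion symbols is a non-zero Brauer class on $X^o_{\overline\Q}$.

The residue of this class along $D_i$ is the leading coefficient of the character $b(e_i,\cdot)$, modulo squares. This character is trivial or equal to $\s_\a$ with $i\in I_\a$, and in the second case the leading coefficient is a square by Lemma 2.3. So the class is unramified on the rational variety $X_{\overline\Q}$, a contradiction. \qed

\medskip
We may thus assume that all $d_\a$ are tame. If $p\mid d_\a$, then $(r_\a/p)$ has mean zero, because $\a$ is odd. Only the term with all $d_\a=1$ remains. Since $\rho$ is surjective, $t$ is equidistributed in $t_0\prod_{p\in S'}A(\Z_p)$. The density of the tuples $q$ is
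$$
\prod_{p\in S'}(1-p^{-1})^{\#I}\prod_{p\notin S'}(1-p^{-1})^{\#I}(1+\#I/p).
$$
The function $\nu_j(t)$ has mean 1, so $1+\#I/p$ is the total mean of $c_p^0$. Summing over $S'$ and the $\la_p$ therefore reassembles the absolutely convergent product
$$
\prod_p(1-p^{-1})^{\#I-\dim A}\,\tau_p(X(\Q_p)).
$$
In $\int\Psi_0$ we integrate first along the fibers of $\rho$. There the argument of $w$ runs through $E$. Summing over the signs of $t_0$ gives $\int\psi\,d\tau_\infty\cdot\int_Ew$. By Lemma 3.2 the factor $\psi$ can be removed with an error $O(Y^{-c})$. This proves Theorem 4.1 b).

\section{Technical theorems}

\sub{7.1}
In this section we prove Proposition 4.3. For $g\in G_J(\A)$ and $z\in\cZ$ put
$$
\Phi(g,z)=e^{-\pa{\k}{h(ug,z)}}\,w(h(ug,z)-h)\,\psi(ug_\infty z),\qquad
\Theta(g)=\sum_{z\in\cZ}\Phi(g,z).
$$
Then $\Theta$ is a function on $G_J(\A)/G_J(\Q)$. The two sides of (\ref{avg}) are $\Theta(1)$ and the mean of $\Theta$ over $U_1(\A)/U_1(\Q)$.

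We represent points of $G_J(\A)/G_J(\Q)$ by elements of $G_J(\hat\Z)\times G_J(\R)$. Finitely many translates of $Z^o$ by $G_J'(\Z)$ cover $Z'$. So Proposition 3.3 gives
\begin{equation}\label{mass}
\sum_{z\in\cZ}|\Phi(g,z)|\le Y_0\|g_\infty\|^C
\end{equation}
with $Y_0$ tame, and it shows that $\Theta$ is tame on compact sets. We approximate point masses by tame functions. It then suffices to prove that
\begin{equation}\label{goal}
\int\Theta(g)f(g)\,dg\ \mbox{ is negligible, where }\ f(g)=f_0(lg)-f_0(g).
\end{equation}
Here $f_0$ is tame, $l$ lies in a fixed compact subset of $G_1(\A)$, and $f$ and $f_0$ are supported in a fixed compact set $\Omega$.

The integral unfolds to the space of pairs $(g,z)$ modulo $G_J(\Q)$. Let $H_z^1\subset H_z^0(\A)$ be the subgroup on which all rational characters have norm 1. The {\em packet} of $(g,z)$ is the set of $(g\eta,z)$ with $\eta\in H_z^1/H_z^0(\Q)$, endowed with its invariant probability measure. The measure on the space of pairs disintegrates into packets, and $\Phi$ is constant on each of them.

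Let $\tilde H_z$ be the simply connected cover of $H_z^+$. A packet in turn disintegrates into translates of $\tilde H_z(\A)/\tilde H_z(\Q)$, which we call {\em periods}. Theorem 8.1 will provide a fixed representation $W'$ of the adjoint group of $G_J$, without non-zero $G_1$-invariants, with the following property. The mean of $f$ over the period through $(g,z)$ is negligible, unless $\|gv\|$ is tame for some non-zero rational $v\in W'$ fixed by $H_z^+$. We must show that the exceptional periods are rare, and we must bound the total mass.

\sub{7.2}
The next lemma uses that all colors of $Z$ have large height.

\begin{st}{Lemma 7.2}
Let $z\in\cZ\cap Z^o$.

a) The torus $T_z$ is generated by one-dimensional $\Q$-subtori, each of which splits over $\Q$ or over $\Q(\sqrt{\s_\a(z)})$ for some $\a$ of type $2a$. Their cocharacters can be taken from a fixed finite set.

b) For a fixed representation $V$ of $G_J$ there is a fixed $\delta_0>0$ with the following property. If $h(z)=h+o(|h|)$ and $\Delta(z)\le Q^{\delta_0}$, then every rational $H_z^0$-eigenvector in $V$ which is not fixed by $G'_J$ has height at least $Q^{\delta_0}$.
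\end{st}

\pf For a color $D_i\cap Z$ put $f_i(g)=s_i(g\hat z_i)$, $g\in G_J$. The zeros of the $f_i$ form the complement of the open double coset $(B\cap G_J)H_z^0$. The divisor of $f_i$ is reduced, and $H_z$ permutes its geometric components transitively. Since $\Pic(G_J)=0$, these components have equations. The equations have the same $B$-weight on $G_J'$, so their number divides $\pa{\varpi_i}{\check\a}$ for all simple roots $\a$ of $G_J$. Hence $f_i$ is geometrically irreducible, or $i\in I_\a$ with $\a$ of type $2a$ and there are two factors. In the second case the factors correspond to the roots $\theta_\pm(z)$, so their field of definition is $\Q(\sqrt{\s_\a(z)})$.

Up to a constant and a character of $G_J$, every rational eigenfunction of $(B\cap G_J)\times H_z^0$ is a monomial in these factors. Every character of $H_z^0$ occurs in such an eigenfunction. This describes the Galois action on the characters of $T_z$. The action factors through a fixed finite group, and a) follows.

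For b) we may assume that $V$ is irreducible. Let $v$ be the eigenvector and $v^*\in V^*$ a highest weight vector. For small $\delta_0$ no $\s_\a(z)$ is a square, by 4.3. So the $f_i$ are irreducible over $\Q$, and
$$
\pa{v^*}{gv}={\rm const}\cdot\chi(g)\prod f_i(g)^{n_i},
$$
with a character $\chi$ and bounded exponents $n_i\ge0$, not all zero. If $p$ is ordinary and $z$ reduces into a color, then the reduction lies in $Z'$, and we choose $g_p\in G_J(\Z_p)$ which moves it into $Z^o$. At all other places take $g_v=1$. Evaluate the identity at $g_v$ and multiply over all places. This gives
$$
\|v\|\gg\Delta(z)^{-C}\exp\Big(\sum n_ih_i(z)\Big).
$$
All $i$ in this sum belong to $J$, which proves b). \qed

\sub{7.3}
We need small primes at which these subtori split.

\begin{st}{Lemma 7.3}
Let $P$ be a fixed positive power of $Q$. Consider the $z\in X^o(\Q)$ with $|h(z)|\ll|h|$ for which fewer than $P^{1/4}$ primes $p\le P$ split in one of the fields $\Q(\sqrt{\s_\a(z)})$. The sum of $e^{-\pa{\k}{h(z)}}$ over these $z$ is negligible.
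\end{st}

\pf Let $d\ne1$ be the squarefree part of $\s_\a(z)$; then $|d|\le Q^C$. Suppose first that $|d|\le\sqrt P$. The product of the $|n^2-d|$, $1\le n\le\sqrt P/2$, has logarithm asymptotic to $\frac12\sqrt P\log P$. Its prime factors are at most $P$, and they split or divide $2d$. Fewer than $P^{1/4}$ split primes would account for at most $\frac12+o(1)$ of this logarithm. So such $d$ do not occur.

For the other $d$ we use Linnik's argument. We have $|\sum_{p\le P}(d/p)|\gg P/\log P$. Raise the sum to a fixed power $j$ with $P^j\ge Q^C$ and apply the quadratic large sieve \cite{HB}. This shows that the number of such $d$ is tame. By Proposition 3.3, each contributes at most a tame multiple of $1/|d|\le P^{-1/2}$. \qed

\sub{7.4}
Call a packet {\em $P$-regular} if $\Phi\ne0$ on it and it contains a pair $(g,z)$ with the following properties: $g$ lies in a fixed compact set, $z$ satisfies the hypotheses of Lemma 7.2 b) for $V=\Lambda^\bullet W'$, and $z$ is not one of the exceptions in Lemma 7.3. By Proposition 3.3 and Lemma 7.3, the other packets contribute a negligible amount to (\ref{goal}).

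\begin{st}{Proposition 7.4}
Let $(g,z)$ be as above, let $V$ be a fixed representation of $G_J$, and let $V_0$ be the space of $H_z^+$-invariants in $V$. Let $1\ll R\le Q$. Suppose that $\|gV'\|\ge R^{\dim V'}$ for every $T_z$-stable rational subspace $V'\subset V_0$. Then the set of $\eta\in H_z^1/H_z^0(\Q)$ such that
$$
\|g\eta v\|\le RP^{-C}\quad\mbox{for some non-zero } v\in V_0(\Q)
$$
has measure at most $P^{-1/5}$. The constant $C$ does not depend on the exponent defining $P$.
\end{st}

\pf We measure local norms after applying $g$. The projections of $V_0$ and of its exterior powers onto the weight spaces of $T_z$ depend algebraically on $z\in Z'$. Their norms are 1 at the primes $p\notin S$ with $z\in Z'(\Z_p)$, which we call {\em good}. All but $O(\log Q)$ primes are good, and the product of the norms over all places is $Q^{O(1)}$. The norms at infinity are tame, since $\psi(ug_\infty z)\ne0$.

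Let $T_0$ be one of the subtori in Lemma 7.2 a), and let $p\le P$ be a good prime at which it splits. A bounded multiple of its cocharacter lifts to $H_z^0$ over $\Q_p$. Evaluate the lift at $p$. If $T_0$ is split over $\Q$, do the same at infinity. This gives an element $b_p\in H_z^1$. Left multiplication by $b_p$ preserves the measure, and it changes heights in $V_0$ by a factor at most $P^{C_0}$.

For $r>0$ let $V_r(\eta)$ be the span of the $v\in V_0(\Q)$ with $\|g\eta v\|\le r$. If $C$ is large, the set in question is covered by a bounded number of sets $\cE$ on each of which, for some $r\le R/P$,
$$
0\ne V_{rP^{-C_0}}(\eta)=V_{rP^{C_0}}(\eta).
$$
This space has height $\ll r^{\dim V_r(\eta)}$. The heights of $T_z$-stable subspaces are constant on the packet, so it is not $T_z$-stable. Subdividing $\cE$, we may assume that it is not stable under a given $T_0$. Note that $V_r(b_p\eta)=V_r(\eta)$ for $\eta\in\cE$.

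For arbitrary $\eta$, let $\pi=\sum\pi_\chi$ be the weight decomposition of the Pl\"ucker vector of $V_r(\eta)$. Call a good prime $p$ {\em unbalanced} for $\eta$ if two non-zero vectors $g\eta\pi_\chi$ have different norms at some place above $p$. The height of $g\eta\pi$ is at most $Q^{O(1)}$. The height of a non-zero $g\eta\pi_\chi$ equals that of $g\pi_\chi$, and so is $\gg1$. Comparing the two heights place by place shows that only $O(\log Q)$ primes are unbalanced for $\eta$.

If $\eta\in\cE$, then $\pi$ has two components with different $T_0$-weights. So $p$ is unbalanced for $\eta$ or for $b_p\eta$. The measure of $\cE$ is therefore at most twice the probability that $p$ is unbalanced. Averaging over the $\gg P^{1/4}$ available primes bounds it by $O(P^{-1/4}\log Q)$. \qed

\sub{7.5}
{\em Proof of Proposition 4.3.} First apply Proposition 7.4 with $V=W'$. No non-zero subspace of $V_0$ is $G_1$-stable, because the conjugates of $H_z^+$ generate $G_1$. By Lemma 7.2 b) we can take for $R$ a fixed power of $Q$. Choose $P=P_1$ with $P_1^C\le R^{1/2}$. Theorem 8.1 then applies to all periods in a $P_1$-regular packet, apart from a set of measure $P_1^{-1/5}$. By (ii), there is a fixed $\delta_1>0$ such that the mean of $f$ over every such packet is at most $Q^{-\delta_1}$ in absolute value.

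Next apply the proposition with $V=\Lambda^\bullet{\rm Lie}(G_J')$, $R\asymp1$ and another value $P=P_2$. For at least half of the periods in a $P_2$-regular packet, all $H_z^+$-stable rational subspaces of ${\rm Lie}(G'_J)$ have height $\gg P_2^{-C}$.

Consider such a period, and take a good prime $p\le(\log Q)^2$. Choose a product of one-parameter unipotent subgroups over $\Q_p$ which is Zariski dense in $H_z^+$. It is a polynomial map of bounded degree, and the height of any subspace which is not $H_z^+$-stable is unbounded along it. Apply the quantitative non-divergence theorem (\cite{KT}, \S9) on large balls; its constants are polynomial in $p$ (compare \cite{EMMV}, \S7). Since the period is invariant, on at least half of it the first minimum of the adjoint lattice is at least $P_2^{-C}$, with a larger $C$.

The norms of the characters of $G_J$ are constant on a packet. By reduction theory, a quarter of each $P_2$-regular packet is therefore represented by elements with $\|g_\infty\|\le P_2^C$. By (\ref{mass}), the integral of $|\Phi|$ over all these packets is at most $P_2^{C'}$. Choose $P_2$ with $P_2^{C'}\le Q^{\delta_1/2}$. The packets which are regular for both $P_1$ and $P_2$ contribute at most $Q^{-\delta_1/2}$ to (\ref{goal}), and the others contribute a negligible amount. \qed

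\section{Some statements on adelic periods}

\sub{8.1}
This section does not use that $Z'$ is spherical. Let $\fg_1$ be the Lie algebra of $G_1$. Let $W$ be the sum of the non-trivial $G_1$-isotypic components of $\Lambda^\bullet\fg_1$, and $W'$ the corresponding sum in $(\Lambda^\bullet W)^{\otimes2}$.

\begin{st}{Theorem 8.1}
Let $g$ lie in a fixed compact subset of $G_J(\hat\Z)\times G_J(\R)$, and let $z\in Z'(\Q)$ have height $Q^{O(1)}$. Let $\mu$ be the probability measure on the image of $g\tilde H_z(\A)$ in $G_J(\A)/G_J(\Q)$. Suppose that $H_z^+$ fixes no non-zero rational vector of tame height in $W'$. Then $\mu(f)$ is negligible for every $f$ as in (\ref{goal}).
\end{st}

We may assume $G_1\neq1$. The measure $\mu$ lives on the orbit $\cY$ of $g$ under $G_1(\A)$. It is invariant under the group $g\tilde H_z(\A)g^{-1}$. We denote the Lie algebra of this group at $p$ by $\fh_p$.

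By strong approximation, a point $y\in\cY\cap\Omega$ has a representative $g_y\in G_1(\A)g$ with bounded real part and integral finite part. If $y$ lies on the period, there is $z_y\in G_1(\Q)z$ with $g_yz_y=gz$ in $Z'(\A)$. We have $h(g_y,z_y)=h(g,z)$, and $(g_y,z_y)$ again satisfies the hypotheses of the theorem. Let $\fh_y$ be the Lie algebra of $H^+_{z_y}$. It has an integral basis of size $Q^{O(1)}$, and so does each term of the central series of its unipotent radical.

Good primes are defined as in 7.4. At a good prime the stabilizer and the groups attached to it are smooth over $\Z_p$, and the semi-simple quotient is quasi-split. In particular, $\fh_p\cap\fg_1(\Z_p)$ has a basis of nilpotent elements. It also contains a nilpotent element whose reduction is non-zero in every simple factor of $\fg_1$.

\sub{8.2}
We first construct generic points.

\begin{st}{Lemma 8.2}
For every good prime $\ell$ there is a probability measure on $g_\ell\tilde H_z(\Q_\ell)g_\ell^{-1}$, supported on elements of norm $\ell^{O(1)}$, whose averaging operator $A_\ell$ has the following property. Let $f$ be supported in $\Omega$, with $|f|\le1$ and with tame level and Lipschitz constant. Let $\Lambda\ge(\log Q)^4$ be tame. Then the average of
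$$
\|A_\ell f-\mu(f)\|_{L^2(\mu)}
$$
over the good primes $\ell\in[\Lambda,2\Lambda]$ not dividing the level is $O(\Lambda^{-c})$.
\end{st}

\pf Let $H_u$ be the unipotent radical of $H_z^+$, and ${\mathfrak n}_\ell\subset\fh_p$ the lattice of integral elements in the Lie algebra of its conjugate by $g_\ell$. Let $E_\ell$ be the average over the compact group generated by $\exp(\ell^{-1}{\mathfrak n}_\ell)$. Let $\bar f$ be the mean of $f$ over the orbits of $gH_u(\A)g^{-1}$.

On an orbit which meets $\Omega$, choose a base point $y\in\Omega$. Decompose $f-\bar f$ orthogonally along the central series $H_u=H_1\supset H_2\supset\cdots$. Each component is invariant under some $H_{j+1}(\A)$ and transforms under $H_j(\A)$ by a non-trivial automorphic character. By the Lipschitz bound, the frequencies of real norm greater than $Q$ carry negligible $L^2$-mass. In the basis attached to $z_y$, the other frequencies are non-zero rational vectors with coordinates of height $Q^{O(1)}$. The operator $E_\ell$ respects the decomposition, and it kills a component unless $\ell$ divides its frequency. A given frequency is divisible by $O(\log Q)$ primes. Hence $\|E_\ell f-\bar f\|^2\ll\Lambda^{-1/2}$ on average over $\ell$.

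The function $\bar f$ lives on the adelic quotient of the simply connected semi-simple group $\tilde H_z/H_u$, and it is spherical at $\ell$. Let $T_\ell$ be the Hecke operator of a bounded regular cocharacter of this group over $\Q_\ell$, lifted to $\tilde H_z$. By property $(\tau)$, which is uniform in the group (\cite{Cl}; \cite{EMMV}, \S4), we have $\|T_\ell\bar f-\mu(f)\|\ll\ell^{-c}$. Put $A_\ell=T_\ell E_\ell$. \qed

\sub{8.3}
The hypothesis of Theorem 8.1 concerns vectors of small height. The next lemma has no restriction on the height.

\begin{st}{Lemma 8.3}
Let $\cE$ be a subset of the period, contained in $\Omega$, whose measure is not negligible. Then no non-zero vector of $W$ is annihilated by all $\fh_y$, $y\in\cE$.
\end{st}

\pf Otherwise choose $\cE$ so that the common kernel $W_0\ne0$ has maximal dimension. Let $P$ be tame and sufficiently large in terms of $\log Q$ and $1/\mu(\cE)$. For each good $p\in[P,2P]$ choose a nilpotent basis $x_1,\dots,x_d$ of $\fh_p\cap\fg_1(\Z_p)$.

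Suppose that $y$ and $y'=by$ lie in $\cE$, where $b=\exp(ax_j/p)$ with $a\in\Z_p$. Then
\begin{equation}\label{ret}
bg_y=g_{y'}\g,\qquad z_{y'}=\g z_y,
\end{equation}
where $\g\in G_1(\Z[1/p])$ is bounded at infinity and has denominator $p^{O(1)}$. There are $P^{O(1)}$ possible $\g$. The algebra $\fh_y$ annihilates $W_0+\g^{-1}W_0$. By maximality, each $\g$ with $\g W_0\ne W_0$ arises from a negligible set of $y$. We delete these sets from $\cE$. Now all $\g$ in (\ref{ret}) preserve $W_0$.

The determinant of such a $\g$ on $W_0$ is a unit of $\Z[1/p]$ which is bounded above and below. So it is $\pm1$, and $\g$ fixes the square of the Pl\"ucker vector of $W_0$. The space $W_0$ is not $G_1$-stable, because $\fh_y$ generates $\fg_1$ as an ideal. So this square has a non-zero component in $W'$. The common fixed space of all the $\g$ in $W'$ is thus non-zero. It is cut out by a bounded number of them, and therefore contains an integral vector $v\ne0$ of size $P^{O(1)}$.

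Put $\b=\mu(\cE)$. For given $p$ and $j$, consider the $y\in\cE$ such that $\cE$ has density less than $\b/4d$ in the orbit of $y$ under $\exp(p^{-1}\Z_px_j)$. They form a set of measure at most $\b/4d$. Hence there is $y\in\cE$ for which all $d$ densities are at least $\b/4d$, for at least half of the primes $p$.

For such $p$, formula (\ref{ret}) shows that the polynomial
$$
a\mapsto\exp(ax_j/p)\,g_{y,p}\,v
$$
has integral values at points of at least $\b p/4d$ different classes modulo $p$. This number exceeds the degree, so the coefficients are integral. Thus $x_jg_{y,p}v\equiv0\pmod p$ for all $j$, that is, $\fh_y$ annihilates $v$ modulo $p$. This holds for $\gg P/\log P$ primes, while the integers involved have size $Q^{O(1)}$. Therefore $\fh_yv=0$. As $v$ has tame height, this contradicts the hypothesis. \qed

\sub{8.4}
Fix an integer $j_0$ with the following property: conjugation by the elements occurring in $A_\ell$, or by $\exp(x/\ell)$ with $x$ integral and nilpotent, maps the principal congruence subgroup of level $\ell^{j_0}$ into $G_1(\Z_\ell)$. We may assume that $\Omega$ is invariant under $G_1(\hat\Z)$ and that $\mu(\Omega)$ is not negligible. For a tame integer $N$, let ${\cal F}_p$ be the set of functions $f$ on $\cY$ with support in $\Omega$, with $|f|\le1$, with Lipschitz constant at most $N$, and of level $Np^{j_0}$.

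\begin{st}{Proposition 8.4}
For every tame $P\ge(\log Q)^2$ there is a good prime $p\in[P,2P]$, not dividing $N$, such that
$$
|\mu(f(b\,\cdot))-\mu(f)|\le P^{-1}\qquad(f\in{\cal F}_p,\ b\in G_1(\Z_p)).
$$
\end{st}

\pf Let $\epsilon>0$ be the inverse of a tame number. Using a partition of unity, we can approximate all $f\in{\cal F}_p$, $p\in[P,2P]$, within $\epsilon$ by bounded linear combinations of a tame number of Lipschitz functions. Apply Lemma 8.2 to these functions, with $\Lambda>2P$ large, and then Chebyshev's inequality. We obtain a tame prime $\ell$ and a subset of $\Omega$, of measure at least $\mu(\Omega)/2$, on which
\begin{equation}\label{gen}
A_\ell f(y)=\mu(f)+O(\epsilon)\quad\mbox{for all $p$ and all }f\in{\cal F}_p .
\end{equation}
By the pigeonhole principle, this set contains a set $\cE$ of non-negligible measure with the following property. For $y,y'\in\cE$ the element $b=g_{y'}g_y^{-1}$ of $G_1(\A)$ is within $\epsilon/N$ of 1 at infinity and is congruent to 1 modulo $N\ell^{j_0}$.

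The components of $b$ away from $\ell$ commute with $A_\ell$. The component at $\ell$ does not affect $A_\ell f$, by the choice of $j_0$. Hence
$$
A_\ell f(y')=A_\ell(f(b_p\,\cdot))(y)+O(\epsilon).
$$
By (\ref{gen}), $b_p$ changes $\mu(f)$ by $O(\epsilon)$, for every $f\in{\cal F}_p$.

Let $\Gamma_p\subset G_1(\Z/p^{j_0})$ be the group generated by these $b_p$ and by the $\exp(x)$, with $x\in\fh_p$ integral and nilpotent. The latter elements preserve $\mu$. The set ${\cal F}_p$ is stable under $G_1(\Z_p)$, and every element of $\Gamma_p$ is a word of length $P^{O(1)}$ in the generators. So every element of $\Gamma_p$ changes $\mu(f)$ by at most $P^{O(1)}\epsilon$. We choose $\epsilon$ to make this at most $P^{-1}$. It remains to find $p$ for which $\Gamma_p$ is the whole group.

For large $p$, a subgroup of $G_1(\Z/p^{j_0})$ which maps onto $G_1(\F_p)$ is the whole group (\cite{LS}, Window 9). Let ${\mathfrak m}\subset\fg_1(\F_p)$ be the span of the logarithms of the unipotent elements in the image of $\Gamma_p$. By Nori's theorem \cite{No}, this image is $G_1(\F_p)$ if ${\mathfrak m}=\fg_1(\F_p)$.

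Suppose that ${\mathfrak m}$ is smaller. It contains the reduction of $\fh_p$, so it is not an ideal. Its Pl\"ucker vector therefore has a non-zero component in $W(\F_p)$. This component is fixed by the unipotent elements in the image of $\Gamma_p$, and hence annihilated by ${\mathfrak m}$. Fix $y\in\cE$. For every $y'\in\cE$, the space ${\mathfrak m}$ contains the reduction of
$$
{\rm Ad}(g_yg_{y'}^{-1})\fh_p={\rm Ad}(g_y)\fh_{y'} .
$$
Thus the $\fh_{y'}$, $y'\in\cE$, have a common non-zero kernel in $W(\F_p)$.

By Lemma 8.3 they have none over $\Q$. This is witnessed by a non-zero minor of size $Q^{O(1)}$, formed from a bounded number of the $\fh_{y'}$. The prime $p$ must divide this minor. So only $O(\log Q)$ primes are excluded. \qed

\sub{8.5}
{\em Proof of Theorem 8.1.} Let $m$ be the invariant probability measure on $\cY$. Let $f_1,f_2$ be tame functions with support in $\Omega$ and $|f_i|\le1$. Take $N$ divisible by their levels and large enough, and take $p$ from Proposition 8.4. Choose an integral nilpotent $x\in\fh_p$ with non-zero reduction in every simple factor, and put $b=\exp(x/p)$. The invariance of $\mu$ gives
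$$
\mu\big(f_1\cdot f_2(b\,\cdot)\big)=\mu\big(f_1(b^{-1}\cdot)\cdot f_2\big).
$$
Both integrands belong to ${\cal F}_p$. With an error $P^{-1}$ we may average them over $G_1(\Z_p)$. This replaces $f_2(b\,\cdot)$ and $f_1(b^{-1}\cdot)$ by their images under the normalized Hecke operators of $b$ and $b^{-1}$. On functions of mean zero these operators have norm $O(p^{-c})$, uniformly in the level \cite{COU}. They commute with differentiation. By Sobolev's inequality the images differ on $\Omega$ from $m(f_2)$ and $m(f_1)$ by at most $Y_0P^{-c}$, with $Y_0$ tame and independent of $P$. By (i),
$$
\mu(f_1)\,m(f_2)-\mu(f_2)\,m(f_1)
$$
is negligible.

Take for $f_1$ the function $f$ of (\ref{goal}), divided by a tame number; it has $m(f_1)=0$. After enlarging $\Omega$ we can take $f_2$ with $m(f_2)\gg1$. It follows that $\mu(f)$ is negligible. \qed

\end{document}
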